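# A polynomial-time approximation scheme for minimum-energy broadcast in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given $n$ points in the plane and a source among them, the minimum-energy broadcast problem asks for transmission ranges $\rho(p)$ that let the source reach every point and minimize $\sum_p\rho(p)^\alpha$. For $\alpha\ge2$ the problem is NP-hard, and the best known approximation ratio has been 4.2 since 2007. We give a deterministic polynomial-time approximation scheme for every fixed $\alpha\ge2$. The same proof gives approximation schemes for the two other classical range assignment problems, strong connectivity and symmetric connectivity. All three problems are APX-hard in three dimensions.

## 1. Introduction

Let $P$ be a set of $n$ points in the plane. A *range assignment* $\rho:P\to\mathbb R_{\ge0}$ creates an arc $p\to q$ whenever $|pq|\le\rho(p)$. Its cost is $\sum_p\rho(p)^\alpha$. The classical problems ask for a cheapest assignment meeting one of three requirements.

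- **Broadcast:** a given source $s\in P$ reaches every point.
- **Strong connectivity:** every point reaches every other point.
- **Symmetric connectivity:** the pairs joined by arcs in both directions form a connected graph on $P$.

All three are NP-hard in the plane and APX-hard in $\mathbb R^3$ for every $\alpha>1$ [11, 12, 16]. De Berg, Bodlaender and Kisfaludi-Bak [5] studied how the complexity of broadcast changes between the line, where it is polynomial, and the plane. They restricted the ranges to $\{0,1\}$ and the points to a strip. We determine the approximability of the unrestricted planar problem for $\alpha\ge2$, the standard range for signal attenuation.

To our knowledge, the previous guarantees for $\alpha\ge2$ in the plane are as follows.

| Problem | Earlier ratios | Best previous ratio |
|---|---|---|
| Broadcast [24] | constant [11, 23], then 6 [2] | $2+2\ln3\approx4.2$ [8] |
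| Strong connectivity | 2 [9, 18] | 1.85 [7] |
| Symmetric connectivity | $5/3+\varepsilon$ [1] | $3/2+\varepsilon$ [17, 22] |

An approximation scheme was known for broadcast with a constant bound on the number of hops [3].

**Theorem 1.** *Fix $\alpha\ge2$ and $\varepsilon>0$. Broadcast, strong connectivity and symmetric connectivity in the plane each have a deterministic polynomial-time $(1+\varepsilon)$-approximation algorithm.*

The exponent of the running time depends on $\alpha$ and $\varepsilon$. We count arithmetic operations on coordinates and costs as unit time. By the hardness results above, the theorem does not extend to higher dimensions unless P = NP.

**The difficulty.** A chain of $N$ equally spaced points carries a message over unit distance at cost about $N^{1-\alpha}$. An input can therefore contain many almost free wires. A solution may have to cross a line many times, and it cannot be rerouted along that line as in Arora's scheme [4], because there may be no points there. Planar-graph methods do not apply directly either. A transmission is directed, serves arbitrarily many points and can jump over wires, and transmissions of all sizes compete. Kisfaludi-Bak and Marx [19] recently extended planar methods to undirected connectivity problems in geometric intersection graphs, but their schemes need objects of similar size.

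**The approach.** We follow Klein's outline [20] of a light spanner, a contraction step and dynamic programming. The first two steps need new arguments.

1. We select transmissions of total weight $O(\log n)\cdot\mathrm{OPT}$ that can simulate any transmission at almost its own cost (Section 4).
2. We spend $O(\varepsilon)\cdot\mathrm{OPT}$ in advance and reduce what remains to a directed Steiner problem of treewidth $O(\log n)$ (Section 5). One layering handles all scales at once.
3. We solve that problem in time single-exponential in the treewidth (Section 6).

The combination of logarithmic width with a single-exponential algorithm also appears in [13].

## 2. Preliminaries

We use three known results.

**Fact A** (Ambühl [2]). If a finite set lies in a disk of radius $r$ and contains its center, then the squared edge lengths of its Euclidean minimum spanning tree sum to at most $6r^2$.

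**Fact B** (Klein, Plotkin and Rao [21]; see also [15]). There is an absolute constant $\beta$ with the following property. For every planar graph with positive edge lengths and every $\Delta>0$, there is a random partition of the vertices in which any two vertices of a part are at graph distance at most $\Delta$, and an edge of length $x$ joins different parts with probability at most $\beta x/\Delta$.

**Fact C** (see Eppstein [14]). Given a planar graph and a rooted spanning tree, one can compute in polynomial time a tree decomposition in which each bag is the union of at most three tree paths to the root. (Triangulate, make one bag per face, and join bags across the non-tree edges.)

Assume $\varepsilon\le1/2$ and that $P$ has at least two points. In the two connectivity problems, choose $s\in P$ arbitrarily. In the symmetric problem, "$p$ reaches $q$ under $\rho$" always means along pairs joined in both directions. We *combine* assignments by taking their pointwise maximum. This preserves all arcs and costs at most the sum of the costs.

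Let $M=\sum|pq|^\alpha$, summed over the edges of a Euclidean minimum spanning tree of $P$. The tree in Fact A has no edge longer than $r$, so the $\alpha$-th powers of its edge lengths sum to at most $6r^\alpha$. This has two consequences.

- **(A1)** A point set of diameter at most $r$ can be symmetrically connected at cost at most $12r^\alpha$. Give each point the length of its longest tree edge.
- **(A2)** $M\le6\,\mathrm{OPT}$ in all three problems. The trees inside the disks of an optimal assignment together connect $P$.

**Lemma 2.** *For any constant $d$, it suffices to prove Theorem 1 when $P\subset[0,2^L)^2$, all pairwise distances are at least $d$, and running time $2^{O(L)}$ is allowed.*

*Proof.* Let $\lambda$ be the length of the longest edge of the minimum spanning tree. Then $\mathrm{OPT}\ge\lambda^\alpha$ and $\operatorname{diam}P\le n\lambda$. Round the points to a grid of spacing $g=\varepsilon\lambda/n$, obtaining a set $P'$.

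Given a feasible assignment for $P$, give each point of $P'$ the largest range of its preimages plus $2g$. Conversely, given a feasible assignment for $P'$, transfer each range to one preimage, and then add $2g$ to the range of every point of $P$. Both operations preserve feasibility. By Minkowski's inequality, each increases $\mathrm{cost}^{1/\alpha}$ by at most $2gn^{1/\alpha}\le2\varepsilon\,\mathrm{OPT}^{1/\alpha}$. So passing to $P'$ loses a factor $1+O_\alpha(\varepsilon)$.

Scale the grid spacing to $d$. Then $P'$ fits in a square of side $O(dn^2/\varepsilon)$, so we can take $L=O(\log n)$. ∎

From now on $P$ is in this form, with $d\ge2$ a sufficiently large constant depending on $\varepsilon$. "Polynomial" means $2^{O(L)}$. Constants in $O(\cdot)$ may depend on $\alpha$ and $\varepsilon$, while those in $O_\alpha(\cdot)$ depend only on $\alpha$.

## 3. Links, tiles and patches

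Put $Q_0=[0,2^L)^2$. All rectangles are axis-parallel and half-open. A *square* means a dyadic subsquare of $Q_0$, possibly of side less than 1. For a square $Q$, write $|Q|$ for its side and $w(Q)=|Q|^\alpha$ for its *weight*. The weight of a set of squares is the sum of their weights. We write $3Q$, $7Q$ and $9Q$ for concentric enlargements. Two squares *touch* if their closures meet.

### 3.1 Links

Let $b\ge9$ be a constant, to be fixed in Lemma 3. A *link* $e$ consists of:

- a *scale* $\sigma_e\in\{1,2,4,\dots,2^L\}$;
- a *window* $W_e$, which is a rectangle made of at most $b\times b$ squares of side $\sigma_e$, called *pixels*;
- two nonempty sets $X_e$ and $Y_e$, each the intersection of $P$ with a union of pixels;
- a *cost* $c_e\ge\sigma_e^\alpha$.

The link provides an arc from every point of $X_e$ to every point of $Y_e$. Each link we use comes with a *realization*: a range assignment of cost at most $c_e$ under which every point of $X_e$ reaches every point of $Y_e$.

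A set $F$ of links has cost $c(F)=\sum_{e\in F}c_e$. It is *feasible* if its arcs let $s$ reach all points and, for strong connectivity, also let all points reach $s$.

**Lemma 3.** *For each of the three problems and a suitable constant $b$, one can compute in polynomial time a family of links that has a feasible subset of cost $(1+O_\alpha(\varepsilon))\mathrm{OPT}$.*

*Proof.* **Broadcast and strong connectivity.** We create a link for each $p\in P$ and each distance $r$ from $p$ to another point. Let $\sigma$ be the largest power of two that is at most $\varepsilon r$. Let $X$ be the points in the square of side $\sigma$ containing $p$. Let $Y$ be the points in the squares of side $\sigma$ that meet the disk of radius $r$ about $p$. The window is the bounding rectangle of these squares, and has at most $4/\varepsilon+2$ pixels per side.

To realize the link, connect $X$ by (A1) and give $p$ range $r+2\sigma$. Its cost is
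$$(r+2\sigma)^\alpha+12(2\sigma)^\alpha=(1+O_\alpha(\varepsilon))r^\alpha .$$
The links of the disks of an optimal assignment form the required subset.

**Symmetric connectivity.** Put $j=\lceil1/\varepsilon\rceil$ and $\kappa=(j+1)^j$. We create a link for each $A\subseteq P$ with $2\le|A|\le\kappa$. Compute the optimal cost $\mathrm{opt}(A)$ of symmetrically connecting $A$ by brute force. If $r=\operatorname{diam}A$, then $\mathrm{opt}(A)\ge(r/\kappa)^\alpha$.

Let $\sigma$ be the largest power of two that is at most $\varepsilon r/\kappa^2$. Let $X=Y$ be the points in the squares of side $\sigma$ that meet $A$, and let the window be the bounding rectangle of these squares. It has at most $2\kappa^2/\varepsilon+2$ pixels per side. By (A1), the link can be realized at cost
$$\mathrm{opt}(A)+12\kappa(2\sigma)^\alpha=(1+O_\alpha(\varepsilon))\,\mathrm{opt}(A).$$

It remains to split an optimal solution into small pieces, an idea from [1]. Root a spanning tree of its two-way edges. At each vertex, sort the child edges by decreasing length and divide them into consecutive groups of $j$, the last possibly smaller. Move each group after the first to a new copy of the vertex, whose range is the longest length in that group. A copy costs at most the average cost of the children in the preceding group. So the copies cost at most $\mathrm{OPT}/j$ in total.

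In the resulting forest, some residue class of depths modulo $j$ carries at most a $1/j$ fraction of the cost. Split each vertex in that class into two copies, one keeping its parent edge and one its child edges. Every component now has height at most $j$ and at most $j$ children per vertex, hence at most $\kappa$ vertices. The components cover all tree edges and cost at most $(1+1/j)^2\mathrm{OPT}$ in total. The links of the nontrivial components form the required subset. ∎

Among links that differ only in cost, keep only a cheapest one. Each window then supports $O(1)$ links of a given scale, which gives the following property.

> **(S)** A set of diameter $O(\sigma)$ meets the windows of only $O(1)$ links of scale $\sigma$.

### 3.2 Tiles and patches

Build a quadtree from $Q_0$ by splitting $Q$ whenever $|Q|>1$ and $3Q$ contains a point of $P$. Call its nodes *cells* and its leaves *tiles*. Each point of $P$ lies in its own unit tile.

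**Lemma 4.**

(a) *For every cell $Q$, the set $7Q$ contains a point of $P$.*

(b) *The sides of touching tiles differ by a factor of at most 2.*

(c) *Suppose a rectangle with sides at most $t$, where $t\ge1$, contains a point of $P$. Then the tiles meeting it have sides at most $t$ and total weight at most $9t^\alpha$.*

*Proof.* (a) This is clear for the root. Otherwise the parent $\hat Q$ was split, and $3\hat Q\subseteq7Q$.

(b) Suppose tiles $Q,Q'$ touch and $|Q'|\ge4|Q|$. Then $3\hat Q\subseteq3Q'$, so $Q'$ would have been split.

(c) If a tile $Q$ with $|Q|>t$ met the rectangle, then $3Q$ would contain the rectangle, and $Q$ would have been split. So the tiles in question lie in a $3t\times3t$ box, and $\sum|Q|^\alpha\le t^{\alpha-2}\sum|Q|^2\le9t^\alpha$. ∎

For a cell $Q$, put $Z(Q)=P\cap9Q$. To *patch* $Q$ means to connect $Z(Q)$ symmetrically. By (A1) this costs at most $\gamma w(Q)$, where $\gamma=12\cdot13^\alpha$. If cells $Q,Q'$ touch and $|Q'|\le|Q|$, then $7Q'\subseteq9Q$. By Lemma 4(a), we obtain:

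> **(P)** If cells $Q$ and $Q'$ touch, then $Z(Q)\cap Z(Q')\ne\emptyset$.

For each tile $Q$, add a *patch link* with scale $|Q|$, window $9Q\cap Q_0$, sets $X=Y=Z(Q)$ and cost $\gamma w(Q)$. Let $\mathcal L$ be the resulting family of all links. It still satisfies (S).

### 3.3 Adjacency graphs and rims

The *adjacency graph* of a finite partition of $Q_0$ into squares joins two squares if they share a boundary segment of positive length. It is a plane graph. Each bounded face consists of the three or four squares around a common point. The squares meeting any rectangle induce a connected subgraph.

For a power of two $h\ge2$, the *$h$-rim* of a link $e$ consists of the squares of side $\sigma_e/h$ that lie in $W_e$ and touch its boundary. There are at most $4bh$ of them, and their total weight is at most
$$4bh^{1-\alpha}\sigma_e^\alpha\le4b\,\sigma_e^\alpha/h.\tag{1}$$
A square that meets $W_e$ but misses the rim lies inside $W_e$ at positive distance from its boundary. Hence:

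> **(R)** If a member of a partition meets $W_e$ and has a neighbor disjoint from $W_e$, then it meets a rim square of $e$.

## 4. A light family of links

A set of links *simulates* $e$ if its arcs let every point of $X_e$ reach every point of $Y_e$.

**Theorem 5.** *One can compute in polynomial time a family $\mathcal L'\subseteq\mathcal L$ with*
$$\Lambda:=\sum_{e\in\mathcal L'}\sigma_e^\alpha=O(LM),$$
*such that every $e\in\mathcal L$ is simulated by a subset of $\mathcal L'$ of cost at most $c_e/(1-\varepsilon)$.*

We need a counting lemma, proved by sampling in the style of Clarkson and Shor [10].

**Lemma 6.** *In a planar graph, let $\mathcal C$ and $\mathcal N$ each be a family of pairwise disjoint connected vertex sets. Suppose every $N\in\mathcal N$ meets at most $t$ members of $\mathcal C$, where $t\ge2$. Then there are at most $2^{18t}|\mathcal C|$ distinct nonempty traces $\{C\in\mathcal C:C\cap N\neq\emptyset\}$ with $N\in\mathcal N$.*

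*Proof.* Form a graph $J$ on $\mathcal C$ by joining two members if some $N\in\mathcal N$ meets both. Fix one such *witness* $N$ for each edge.

Take any $\mathcal C'\subseteq\mathcal C$, and sample its members independently with probability $1/t$. An edge of $J[\mathcal C']$ *survives* if its ends are exactly the sampled sets that meet its witness. This has probability at least $t^{-2}(1-1/t)^{t-2}\ge1/(3t^2)$.

The witness of a surviving edge contains a path between its two ends whose interior avoids all sampled sets. Different surviving edges have different, hence disjoint, witnesses. So the sampled sets and surviving edges form a minor of the planar graph, with at most three times as many edges as vertices. Taking expectations shows that $J[\mathcal C']$ has at most $9t|\mathcal C'|$ edges.

Thus $J$ has a vertex ordering in which each vertex has at most $18t$ later neighbors. It therefore has at most $2^{18t}|\mathcal C|$ nonempty cliques. Every trace is a clique. ∎

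### Proof of Theorem 5

Let $G_0$ be the adjacency graph of the tiles. By Lemma 4(b), its degrees are at most 8. Give an edge $QQ'$ length $w(Q)+w(Q')$, and identify each point of $P$ with its tile. By (P), the patch links of a connected set of tiles let all points in those tiles reach one another.

For each edge $pq$ of the minimum spanning tree, take a rectangle with sides at most $2|pq|$ that contains $p$ and $q$. Let $S$ be the set of tiles meeting these rectangles. It is connected and contains $P$. By Lemma 4(c), $w(S)=O(M)$.

Set $\eta=\varepsilon/(3\gamma)$. Let $h$ be a constant power of two with $h\ge4b/\eta$, and put $m=4bh$. For each scale $\sigma$, we will keep $O(M/\sigma^\alpha)$ links so that the following holds.

> **(∗)** Each discarded link $e$ is simulated by at most one kept link, of cost at most $c_e$, together with patch links of total cost at most $\varepsilon c_e$.

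This suffices. Summing over the $L+1$ scales gives $\Lambda=O(LM)$. The patch links in (∗) may themselves be discarded, but each is strictly cheaper than $e$. By induction on cost, $e$ is simulated by kept links of total cost at most
$$c_e+\frac{\varepsilon c_e}{1-\varepsilon}=\frac{c_e}{1-\varepsilon}.$$

Fix $\sigma$, and consider only links of this scale. If $w(S)\le\eta\sigma^\alpha$, discard them all, since the patch links of $S$ establish (∗). So assume $w(S)>\eta\sigma^\alpha$. In particular, $\sigma^\alpha=O(M)$.

Let $N_e$ be the set of tiles meeting $W_e$. By Lemma 4(c), these tiles have sides at most $b\sigma$, and $w(N_e)\le9(b\sigma)^\alpha$. By (S), each $N_e$ intersects $O(1)$ other such sets.

**Heavy links.** Call $e$ *heavy* if $w(S\cap N_e)>\eta\sigma^\alpha$, and *light* otherwise. Each tile lies in $O(1)$ sets $N_e$, so there are $O(M/\sigma^\alpha)$ heavy links. Keep all of them.

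**Representatives of a light link.** For a light link $e$, let $T_e$ consist of $S\cap N_e$ and all tiles contained in squares of the $h$-rim of $e$. Then $T_e$ contains $X_e\cup Y_e$, and $w(T_e)\le2\eta\sigma^\alpha$ by (1).

We claim that $T_e$ has at most $m$ components. The set $S$ is connected, and it is not contained in $N_e$ because $e$ is light. So every component of $S\cap N_e$ has a neighbor outside $N_e$. By (R), every component of $T_e$ therefore contains a tile meeting some rim square. That rim square either lies within this one tile or is a union of tiles of $T_e$. In both cases the component contains all tiles meeting the rim square. There are at most $m$ rim squares, which proves the claim.

Choose one point of $X_e$ from each component that contains one, and call the resulting set $X'_e$. Define $Y'_e$ in the same way.

**Selecting light links.** Put $\Delta=\eta\sigma^\alpha/(2m)$. Say that $e'$ *replaces* $e$ if, in $G_0$, every point of $X'_e$ is within distance $\Delta$ of $X_{e'}$, and every point of $Y'_e$ is within distance $\Delta$ of $Y_{e'}$. Scan the light links in order of nondecreasing cost. Keep a link unless a previously kept light link replaces it.

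Suppose $e$ is discarded because of $e'$. Take the patch links of $T_e$ and of the at most $2m$ paths that witness the replacement, ignoring paths with no edges. These tiles weigh at most $2\eta\sigma^\alpha+2m\Delta=3\eta\sigma^\alpha$. Their patch links therefore cost at most $\varepsilon\sigma^\alpha\le\varepsilon c_e$.

With these links, every point of $X_e$ reaches its representative and then a point of $X_{e'}$. Through $e'$ it reaches all of $Y_{e'}$, then all of $Y'_e$, and then all of $Y_e$. This proves (∗).

**Counting the kept light links.** Choose a constant fraction $\mathcal K$ of the kept light links whose sets $N_e$ are pairwise disjoint. It is enough to show $|\mathcal K|=O(M/\sigma^\alpha)$.

Apply Fact B to $G_0$ with parameter $\Delta$, and split each part into its connected components. This separates no further edges. The number of parts meeting a connected set $N$ is at most one plus the number of separated edges inside $N$. Its expectation is thus at most $1+8\beta w(N)/\Delta$.

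This bound is $O(1)$ for $N=N_e$, and $O(M/\sigma^\alpha)$ for $N=S$. By Markov's inequality, there are a constant $t\ge2$ and a partition with both of the following properties:

- for at least half of the links $e\in\mathcal K$, which we call *good*, $N_e$ meets at most $t$ parts;
- the family $\mathcal C$ of parts meeting $S$ has size $O(M/\sigma^\alpha)$.

Define the *type* of a good link $e$ to be the pair consisting of the set of parts meeting $X_e$ and the set of parts meeting $Y_e$. Both are subsets of the trace of $N_e$ on $\mathcal C$. By Lemma 6, there are at most $4^t2^{18t}|\mathcal C|$ types.

No two good links have the same type, because the earlier one would replace the later one. Hence $|\mathcal K|=O(M/\sigma^\alpha)$. The random partition is used only in this analysis, so the construction is deterministic. ∎

## 5. Reduction to logarithmic treewidth

**Theorem 7.** *One can compute in polynomial time $O(L)$ pairs $(D_a,\rho_a)$ with the following properties. Each $\rho_a$ is a range assignment. Each $D_a$ is a digraph with nonnegative node costs whose nodes include $P$, given with a tree decomposition of width $O(L)$ of its underlying undirected graph. Moreover:*

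(i) *From any node set $U\supseteq P$ of $D_a$, one can compute an assignment of cost at most $\mathrm{cost}(U)+\mathrm{cost}(\rho_a)$ under which a point $p$ reaches a point $q$ whenever it does so in $D_a[U]$.*

(ii) *For every $F\subseteq\mathcal L'$, there are an index $a$ and a node set $U\supseteq P$ such that $D_a[U]$ contains a path for every arc provided by $F$, and*
$$\mathrm{cost}(U)+\mathrm{cost}(\rho_a)\le(1+\varepsilon)c(F)+2\varepsilon M.$$

The proof occupies the rest of this section.

### 5.1 Simplifying the window boundaries

We now use $h$-rims with a new power of two $h=\Theta(L)$. A *rim cell* is a cell that belongs to the $h$-rim of some link of $\mathcal L'$. A *block* is an inclusion-maximal square among the tiles and rim cells.

The blocks are cells, and they partition $Q_0$. Every rim square lies within a single block, because it is either a rim cell or contained in a tile. Let $G$ be the adjacency graph of the blocks.

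For every rim cell $Q$, declare $Q$ and all tiles meeting $7Q$ to be *prepaid*. By Lemma 4(a), Lemma 4(c) and (1), the prepaid cells have total weight $O(\Lambda/h)$. Since $\Lambda=O(LM)$, we can fix $h=\Theta(L)$ so that patching all of them costs at most $\varepsilon M$.

For $e\in\mathcal L'$, let $R_e$ be the set of blocks meeting $W_e$. It is connected in $G$. Call $e$ *absorbed* if $R_e$ contains a block of side greater than $b\sigma_e$, and *live* otherwise.

- If $e$ is absorbed, the large block $Q$ is not a tile, by Lemma 4(c). So it is a rim cell, and $W_e\subseteq3Q$. Hence every block of $R_e$ is prepaid.
- If $e$ is live, the area argument of Lemma 4(c) gives
$$w(R_e)\le9(b\sigma_e)^\alpha.\tag{2}$$

Call a block *active* if it belongs to some $R_e$. The active blocks have total weight $O(\Lambda)$.

The *regions* are the sets $R_e$ for live links $e$, and the singletons $\{Q\}$ for active blocks $Q$, counted with multiplicity. Their weights sum to $O(\Lambda)$. A block in the region of a live link of scale $\sigma$ has side at most $b\sigma$. By (S), each block therefore lies in the regions of $O(1)$ live links of each scale. So each block lies in at most $\mu=O(L)$ regions.

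### 5.2 A metric that counts region boundaries

Give each edge $QQ'$ of $G$ the length
$$\ell(QQ')=\text{the number of regions containing exactly one of }Q,Q'.$$
Thus $0\le\ell\le2\mu$. Fix a root block, and let $f(Q)$ be the $\ell$-distance from the root to $Q$.

**Lemma 8.** $\displaystyle\sum_{QQ'\in E(G)}\ell(QQ')\min\{w(Q),w(Q')\}=O(\Lambda)$.

*Proof.* Along a side of a block $Q$ that is interior to $Q_0$, there is either one neighbor at least as large as $Q$, or there are smaller neighbors whose sides sum to $|Q|$. So $\min\{w(Q),w(Q')\}$, summed over all neighbors $Q'$, is at most $4w(Q)$. A region $R$ therefore contributes at most $4w(R)$ to the sum. ∎

Let $\partial R_e$ be the set of blocks of $R_e$ that have a neighbor outside $R_e$.

**Lemma 9.** *For every live link $e$, the values of $f$ on $\partial R_e$ lie in an interval of length $O(L)$.*

*Proof.* By (R), every block of $\partial R_e$ meets a rim square of $e$, and hence contains it. Walk once around the rim, along four straight segments through the centers of the rim squares. Recording each change of block gives a walk in $G$ that visits all of $\partial R_e$. It has at most $4bh$ steps, and all its blocks have side at least $\sigma_e/h$. It suffices to bound its $\ell$-length.

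Singleton regions contribute at most 2 per step. Live links of a fixed scale $\sigma$ contribute $O(1)$ per step. They contribute nothing in either of the following cases.

- If $\sigma<\sigma_e/(bh)$, their regions contain no block of the walk, because those blocks are too large.
- If the two blocks of a step lie in a common square of side $\sigma$, each window of scale $\sigma$ contains both or misses both.

If the two blocks of a step do not lie in a common square of side $\sigma$, their common boundary lies on a line of the grid of spacing $\sigma$. The four segments cross such lines at most $4(1+b\sigma_e/\sigma)$ times. The walk therefore has length
$$O(h)+\sum_{\sigma\ge\sigma_e/(bh)}O(1+\sigma_e/\sigma)=O(h+L)=O(L),$$
where the sum runs over at most $L+1$ powers of two. ∎

### 5.3 Layering

Let $k\ge2\mu$ be an integer with $k=\Theta(L)$, to be fixed below. For $a\in\{0,\dots,k-1\}$, define *thresholds*
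$$\theta_i=a+\tfrac12+ik\qquad(i\ge0).$$
A *zone of level $i$* is a connected component of the subgraph of $G$ induced by $\{f>\theta_i\}$. For a zone $K$, let $\delta(K)$ be the set of edges with exactly one end in $K$, and let $\Gamma_K$ be the set of all ends of these edges.

An edge *crosses* a threshold that lies between the $f$-values of its ends. Since $\ell\le k$, each edge crosses at most one threshold. Hence the sets $\delta(K)$ partition the edges that cross a threshold.

The complement of a zone $K$ of level $i$ is connected. Indeed, $\{f<\theta_i\}$ is connected through shortest paths to the root, and every other zone of level $i$ is adjacent to it. So $\delta(K)$ is a minimal cut and corresponds to a simple cycle in the planar dual. That cycle visits the outer face at most once. We can therefore list the edges of $\delta(K)$ so that consecutive edges lie on a common bounded face.

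A bounded face has three or four blocks, which all touch. This has two consequences.

- **(Z1)** The set $\Gamma_K$ is connected in $G$.
- **(Z2)** Patch the smaller end of every edge of $\delta(K)$, breaking ties arbitrarily. By (P), the union $Z_K$ of the sets $Z(Q)$ of these blocks becomes symmetrically connected. Also by (P), $Z_K$ meets $Z(Q)$ for every $Q\in\Gamma_K$.

Let $\rho_a$ combine the patches in (Z2), for all zones, with the patches of all prepaid cells. If $a$ is uniformly random, an edge $QQ'$ crosses a threshold with probability at most $\ell(QQ')/k$. By Lemma 8,
$$\mathbb E[\mathrm{cost}(\rho_a)]\le\varepsilon M+O(\Lambda/k).\tag{3}$$

Call a live link $e$ *cut* if some $\Gamma_K$ meets $R_e$ without being contained in it. In that case $\Gamma_K$ contains a block of $\partial R_e$, by (Z1). Some threshold is then within $2\mu$ of a value of $f$ on $\partial R_e$. By Lemma 9,
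$$\Pr[e\text{ is cut}]=O(L/k).\tag{4}$$

The constants in (3) and (4) do not depend on $k$. Fix $k=\Theta(L)$ so large that the bound in (3) is at most $2\varepsilon M$, and the bound in (4) is at most $\varepsilon/(9\gamma b^\alpha)$.

### 5.4 The digraphs

Obtain an undirected graph $G_a$ from $G$ as follows. For every zone $K$, delete the edges of $\delta(K)$, and add a vertex $z_K$, called a *hub*, adjacent to all of $\Gamma_K$.

The digraph $D_a$ has the following nodes.

| Node | Cost |
|---|---|
| each point of $P$ | $0$ |
| each hub | $0$ |
| each active block $Q$ | $0$ if prepaid, otherwise $\gamma w(Q)$ |
| each live link $e$ that is not cut | $c_e$ |

A link node $e$ has arcs from the points of $X_e$ and to the points of $Y_e$. There are two-way arcs between each active block and the points inside it. There are also two-way arcs along each edge of $G_a$ whose ends are both nodes of $D_a$.

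**Proof of (i).** Combine $\rho_a$, the realizations of the links in $U$, and the patches of the blocks in $U$ that are not prepaid. The cost is as claimed.

Associate the set $\{p\}$ with a point $p$, the set $Z(Q)$ with a block $Q\in U$, and the set $Z_K$ with a hub $z_K$. Each of these sets is symmetrically connected under the combined assignment. By (P) and (Z2), the sets of two such nodes intersect whenever the nodes are adjacent. A passage through a link node goes from a point of $X_e$ to a point of $Y_e$, and is provided by the realization of $e$. So every path between points in $D_a[U]$ can be followed.

**Proof of (ii).** For each $a$, let $U$ consist of all nodes of cost zero, all live uncut links of $F$, and the blocks of $R_e$ for every cut link $e\in F$.

If $e\in F$ is absorbed or cut, then $R_e\subseteq U$. This set is connected in $G$, and each deleted edge can be bypassed through a hub. So all points of $W_e$ reach one another in $D_a[U]$. Every other link of $F$ belongs to $U$. Thus all required paths exist.

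By (2), the blocks taken for a cut link $e$ cost at most $9\gamma b^\alpha c_e$. Our choice of $k$ gives
$$\mathbb E[\mathrm{cost}(U)+\mathrm{cost}(\rho_a)]\le(1+\varepsilon)c(F)+2\varepsilon M.$$
Some $a$ therefore satisfies this bound.

### 5.5 The tree decomposition

We first decompose $G_a$. Regard $V(G)$ as an additional zone of level $-1$, with no hub. The *children* of a zone $K$ of level $i$ are the zones of level $i+1$ inside it. This arranges the zones in a rooted tree.

Let $S_K=\{Q\in K:f(Q)<\theta_{i+1}\}$. Let $H_K$ be the subgraph of $G_a$ induced by $S_K$, the hubs of the children of $K$, and $z_K$ if it exists.

No edge crosses two thresholds. Consequently, $H_K$ is obtained from $G$ by contracting each child of $K$ to its hub and the complement of $K$, if nonempty, to $z_K$. All these sets are connected, so $H_K$ is planar. Furthermore, $G_a$ is the union of the graphs $H_K$. They overlap only in hubs, and $z_K$ belongs exactly to the graphs of $K$ and its parent.

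Fix a shortest-path tree of $G$ from the root block. Construct a spanning tree of $H_K$ as follows. Join each block of $S_K$ to its shortest-path parent if that parent is in $S_K$, and to $z_K$ if the parent is outside $K$. Attach the hubs of the children as leaves. The root is $z_K$, or the root block if $K=V(G)$.

A path to the root in this tree consists of at most two hubs and a piece of a shortest path inside $S_K$. That piece has $\ell$-length less than $k$, since $f$ varies by less than $k$ on $S_K$.

Apply Fact C to each $H_K$. For each hub, join a bag containing it in one of its two graphs to a bag containing it in the other. The result is a tree decomposition of $G_a$. Each bag consists of at most six hubs and at most three paths of $G$, each of $\ell$-length less than $k$.

Next, assign to each node $v$ of $D_a-P$ a vertex set $B_v$ of $G_a$. For a block or hub, put $B_v=\{v\}$. For a link, put
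$$B_e=R_e\cup\{z_K:\Gamma_K\subseteq R_e\}.$$
The set $B_e$ is connected in $G_a$. Indeed, if an edge inside $R_e$ belongs to $\delta(K)$, then $\Gamma_K\subseteq R_e$ because $e$ is not cut, and $z_K$ bypasses that edge.

Replace each bag by the set of nodes $v$ for which $B_v$ meets it. The sets $B_v$ are connected, and every arc of $D_a-P$ comes from an edge of $G_a$. So this gives a tree decomposition of $D_a-P$.

We now bound its width. A path of $\ell$-length less than $k$ meets at most $\mu+k$ regions: at most $\mu$ contain its first block, and entering any other region adds one to its length. A hub belongs to at most $\mu+1$ sets $B_v$. Each new bag therefore has at most
$$3(\mu+k)+6(\mu+1)=O(L)$$
nodes.

Finally, let $p\in P$. For every neighbor $v$ of $p$, the set $B_v$ contains the block of $p$. So all neighbors of $p$ lie in one bag. Attach a copy of that bag with $p$ added. Doing this for every point gives a tree decomposition of $D_a$ of width $O(L)$, and proves Theorem 7. ∎

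## 6. Solving the reduced instances

The next lemma applies the rank-based method of Bodlaender, Cygan, Kratsch and Nederlof [6]. We include the argument because we need directed versions.

**Lemma 10.** *Let $D$ be a digraph with nonnegative node costs, let $s\in P\subseteq V(D)$, and suppose a tree decomposition of width $t$ is given. In time $2^{O(t)}$ times a polynomial, one can find a cheapest $U\supseteq P$ such that $s$ reaches all of $P$ in $D[U]$, or report that none exists. The same holds if all of $P$ must also reach $s$.*

*Proof.* We treat the second problem. For the first, discard the nodes unreachable from $s$ and omit $A_2$ throughout.

We may assume that $D[U]$ is strongly connected. So we seek a triple $(U,A_1,A_2)$ minimizing $\mathrm{cost}(U)$, where $P\subseteq U$ and $A_1,A_2$ are arc sets of $D[U]$ satisfying two conditions:

- both graphs $(U,A_i)$ are connected when directions are ignored;
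- every node of $U\setminus\{s\}$ has in-degree one in $A_1$ and out-degree one in $A_2$, and these two degrees are zero at $s$.

These conditions say exactly that $A_1$ and $A_2$ are spanning arborescences directed away from and toward $s$.

Add $s$ to every bag, and pass to a nice tree decomposition with root bag $\{s\}$ in which each arc is introduced once. A *partial solution* at a bag $B$ is a triple on the nodes and arcs introduced at or below it. It must contain all points of $P$ introduced so far, exceed no prescribed degree, and meet the degree conditions outside $B$. Every component of each $(U,A_i)$ must meet $B$.

The *signature* of a partial solution records $U\cap B$ and the two relevant degrees of each node in that set. There are at most $5^{t+2}$ signatures.

Fix a signature. A partial solution induces partitions $\pi_1,\pi_2$ of $U\cap B$ by connectivity. Associate with it a vector over $\mathbb F_2$, indexed by the pairs $(J_1,J_2)$ of subsets of $U\cap B$ that both contain $s$. The entry is 1 exactly when $J_i$ is a union of classes of $\pi_i$ for both $i$.

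Consider the remaining part of any complete solution with this signature. It induces partitions $\pi'_1,\pi'_2$, and a vector, in the same way. A partial solution with the same signature completes it exactly when both joins $\pi_i\vee\pi'_i$ have a single class. If the join has $j$ classes, exactly $2^{j-1}$ sets containing $s$ are unions of classes of both partitions. So a partial solution is a valid completion exactly when the two vectors have inner product 1.

For each signature, scan the candidate partial solutions by nondecreasing cost. Keep one only if its vector is linearly independent of those already kept. At most $4^{t+2}$ are kept. A discarded vector is a sum of kept vectors of no greater cost. If it has inner product 1 with some vector, then so does one of those summands. Hence this pruning preserves an optimal solution.

Process the decomposition bottom-up. At each bag, generate candidates from the kept solutions of its child, or from pairs of kept solutions of its two children, and then prune. Each step takes $2^{O(t)}$ times polynomial time. ∎

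**Proof of Theorem 1.** Normalize the instance by Lemma 2, and construct $\mathcal L$, $\mathcal L'$ and the pairs $(D_a,\rho_a)$. Apply Lemma 10 to every $D_a$, using its second version for strong connectivity. Convert each solution found into a feasible assignment by Theorem 7(i), and return the cheapest. The widths are $O(L)$, so the total time is $2^{O(L)}=n^{O(1)}$.

By Lemma 3 and Theorem 5, some feasible $F\subseteq\mathcal L'$ has cost $(1+O_\alpha(\varepsilon))\mathrm{OPT}$. By Theorem 7(ii) and (A2), the returned assignment costs at most
$$(1+\varepsilon)c(F)+2\varepsilon M=(1+O_\alpha(\varepsilon))\mathrm{OPT}.$$
Rescaling $\varepsilon$ by a constant depending only on $\alpha$ completes the proof. ∎

## 7. Open problems

The exponent of our running time grows rapidly with $1/\varepsilon$, and we do not know whether it can be made independent of $\varepsilon$. We use $\alpha\ge2$ in (A1), (A2), Lemma 4(c) and inequality (1), so the range $1<\alpha<2$ remains open. Patching can increase the number of hops, so our results do not cover the hop-bounded problems of [3, 5].
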